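\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\la}{\lessapprox}
\newcommand{\bz}{{\bar z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Blow-up for Schr\"odinger maps without symmetry]{Construction of blow-up solutions to the Schr\"odinger map equation without symmetry}
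\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Schr\"odinger maps into the two-sphere, on the plane or on an arbitrary closed oriented Riemannian surface. Finite-time blow-up has so far been known only for equivariant maps on the plane. We construct smooth finite-time blow-up solutions with no symmetry assumption. By attaching a small bubble to any smooth map at any point, we obtain a curve of initial data such that every $H^4$-close curve contains a blow-up datum. The singularity is a single degree one bubble of size $(T-t)^{1+o(1)}$. Blow-up therefore occurs in every homotopy class, and arbitrarily close to the least energy in every nonzero degree.

The proof adapts the conjugation identity and the local virial correction that Kim and Kwon used for the self-dual Chern--Simons--Schr\"odinger equation. The variable $\bar\partial u$ solves a covariant Schr\"odinger equation whose operator is repulsive in all angular modes. This yields a bound on the acceleration of the map, which alone determines the motion of the bubble.
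\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns singularity formation for Schr\"odinger maps in two space dimensions. We show that smooth solutions blow up in finite time on the plane and on every closed oriented surface. The blow-up survives small perturbations without any symmetry, once one real parameter is adjusted.

\subsection{Schr\"odinger map equation}

Let $\Sigma$ be a closed oriented Riemannian surface or the Euclidean plane. The equation is
\begin{equation}\tag{SM}\label{SM}
\partial_tu=u\times\Delta_\Sigma u,\qquad u:[0,T)\times\Sigma\to\Sp\subset\R^3 .
\end{equation}
It is the Landau--Lifshitz model of an isotropic ferromagnet without damping.

\subsubsection*{Cauchy theory}
When $\Sigma=\R^2$, a \emph{smooth map} is required to differ from a constant by a function lying in every $H^k$. A curve of smooth maps is \emph{continuous} if it is continuous in every $H^k$. We use the standard local theory \cite{SSB,DW,McG}. Each smooth datum has a unique maximal smooth solution on some $[0,T)$. The solution depends continuously on the datum on compact subintervals. If $T<\infty$, then $\|du(t)\|_{H^2}$ is unbounded.

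\subsubsection*{Conservation laws and self-duality}
The energy $E[u]=\frac12\int|du|^2$ and the degree are conserved. Let $\psi$ and $w$ be the components of $\partial u$ and $\bar\partial u$, normalized as in Section~\ref{ss:frames}. Then
\[
E[u]=4\int(|\psi|^2+|w|^2),\qquad \pi\deg u=\int(|\psi|^2-|w|^2),
\]
so that $E[u]=4\pi\deg u+8\int|w|^2$.

\subsubsection*{Static solutions}
Holomorphic maps, for which $w=0$, are static. On the plane, those of degree one are $\mathcal R\,\Pi(\frac{z-a}{\lambda})$. Here $\mathcal R\in SO(3)$, and $\Pi:\C\to\Sp$ is the orientation preserving inverse stereographic projection. They have energy $4\pi$, and $|\psi|$ equals
\[
Q_{\lambda,a}(z)=\frac{\lambda}{\lambda^2+|z-a|^2}.
\]

\subsection{Known results}

On the plane, small data are global by Bejenaru, Ionescu, Kenig and Tataru \cite{BIKT}. For large data without symmetry there are conditional results, such as \cite{DS}.

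Much more is known for $m$-equivariant maps on the plane. For $m\ge3$, harmonic maps are asymptotically stable within their equivariance class \cite{GKT,GNT}. For $m=1$ they are unstable in the energy space \cite{BT}. Merle, Rapha\"el and Rodnianski \cite{MRR} constructed a codimension one set of smooth $1$-equivariant data that blow up at the rate $\lambda(t)\sim(T-t)|\log(T-t)|^{-2}$. Perelman \cite{Per} found a continuum of rates, and Jendrej, Xu, Yuan and Zhao \cite{JXYZ} recently obtained quantized rates. Equivariant bubble towers in infinite time are constructed in \cite{Yin}.

For neighboring equations the symmetry has been removed. D\'avila, del Pino and Wei \cite{DPW} did so for the harmonic map heat flow, and Wei, Zhang and Zhou \cite{WZZ} for the Landau--Lifshitz--Gilbert equation with positive damping. Both works use parabolic gluing. For wave maps, Krieger, Miao and Schlag \cite{KMS} proved that certain corotational blow-up solutions are stable under nonsymmetric perturbations.

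For \eqref{SM}, to our knowledge, no finite-time blow-up solution was known outside the equivariant class, and none was known on a closed surface.

\subsection{Main results}

We fix an isothermal coordinate $z$ centered at the point $x_0$ below.

\begin{thm}[Blow-up without symmetry]\label{thm:main}
Let $v:\Sigma\to\Sp$ be smooth, $x_0\in\Sigma$ and $\varepsilon>0$. There are a continuous curve of smooth maps $(u_0^s)_{s\in[-1,1]}$ and $\varepsilon'>0$ with the following properties.
\begin{itemize}
\item (Initial data) $u_0^s=v$ outside $B(x_0,\varepsilon)$, $\deg u_0^s=\deg v+1$, and $E[u_0^s]<E[v]+4\pi+\varepsilon$.
\item (Blow-up in codimension one) Let $(\tilde u_0^s)_{s\in[-1,1]}$ be any continuous curve of smooth maps with $\sup_s\|\tilde u_0^s-u_0^s\|_{H^4}<\varepsilon'$. For some $s$, the solution $u$ of \eqref{SM} with datum $\tilde u_0^s$ blows up at a time $T<\varepsilon$.
\item (Description of the blow-up) For this solution there are $\lambda(t)>0$, $a(t)\to a_*\in B(x_0,\varepsilon)$ and $\mathcal R(t)\in SO(3)$ such that, as $t\uparrow T$:
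\begin{enumerate}
\item (Rate) $\|du(t)\|_{L^\infty}\sim\lambda(t)^{-1}$ and
\[
\lambda(t)=(T-t)\exp\big(O(|\log(T-t)|^{1/2})\big).
\]
\item (Profile) $\mathcal R(t)^{-1}u(t,a(t)+\lambda(t)y)\to\Pi(y)$ locally uniformly in $y\in\C$.
\item (Energy quantization) $u(t)$ converges to a map $u^*$ in $H^1_{\rm loc}(\Sigma\setminus\{a_*\})$, and $\frac12|du(t)|^2\rightharpoonup\frac12|du^*|^2+4\pi\delta_{a_*}$ as measures.
\end{enumerate}
\end{itemize}
\end{thm}

\begin{cor}\label{cor:degrees}
Let $d\in\mathbb Z$ and $\varepsilon>0$. Some smooth solution of degree $d$ blows up in finite time and has energy below $4\pi|d|+\varepsilon$ if $d\ne0$, and below $8\pi+\varepsilon$ if $d=0$.
\end{cor}

\begin{proof}
The equation does not involve the orientation of $\Sigma$, so we may assume $d\ge0$. Gluing concentrated bubbles into a constant map gives $v$ of degree $d-1$ with energy close to $4\pi|d-1|$. Apply Theorem~\ref{thm:main}.
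\end{proof}

\emph{Comments on Theorem \ref{thm:main}.}

1. \emph{Domain and background.} Neither the metric nor $v$ needs any symmetry, and $v$ may be large. The theorem covers the round sphere and flat tori. On the plane, a constant $v$ gives degree one maps of nearly minimal energy, as in \cite{MRR}, but now the perturbation is arbitrary.

2. \emph{Codimension one.} The adjusted parameter is the ratio between the speeds at which the bubble rotates and shrinks. This is the rotational instability discussed in \cite{MRR,BW,KK}. We prove that the blow-up set meets every nearby curve. We do not prove that it is a manifold.

3. \emph{The rate.} Our rate is consistent with the law of \cite{MRR}. We expect that law to hold here, but we do not prove it.

4. \emph{Origin of the method.} Kim and Kwon \cite{KK} conjugate their equation by the Bogomol'nyi operator and reach a repulsive Hamiltonian equation. They then absorb the dangerous local terms of a higher order energy by a truncated virial functional. We follow this plan. Its linear ancestors are in \cite{RS,RR,MRR,MRR2}, and Kim, Kwon and Oh \cite{KKO} first used nonlinearly conjugated variables as the main unknowns in such a construction. Working at the level of $H^4$, gaining a logarithm in the modulation equation, and concluding by connectedness all go back to \cite{MRR}. The moving frame formalism is that of \cite{CSU}, and the equation for $w$ is used under equivariance in \cite{GKT,GNT,BT}. For its parabolic analogue without symmetry, see \cite{SW}.

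\subsection{Strategy of the proof}

1. \emph{Conjugated variables.} We never linearize around a profile. We work with $w$, the velocity $p=\partial_tu$, and their covariant time derivatives $f=D_tw$ and $g=D_tp$. Both $w$ and $f$ solve Schr\"odinger equations for the operator $D_\bz D_z$.

2. \emph{Formal law.} Near the bubble, $p\approx-\omega(z-a)\psi$ for a complex number $\omega$, and $\dot\lambda/\lambda\approx\Re\omega$. The natural size of $\|g\|_{L^2}$ is $\lambda|\omega|^2$. Since $z\,Q_{1,0}$ fails logarithmically to be square integrable, a bound of this size already implies
\[
\dot\omega=-\omega^2+O(|\omega|^2|\log\lambda|^{-1/2}).
\]
The bubble collapses if $\omega$ stays near the negative real axis.

3. \emph{Propagation of the bound on $g$.} An exact covariant energy identity avoids any loss of derivatives. It leaves a term localized at the bubble, whose constant is not small. We absorb this term by a local virial functional for $f$. The virial density is pointwise positive, so no decomposition into angular modes is needed.

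4. \emph{Shape of the solution.} All remaining information comes from $\bar\partial$-estimates at a fixed time. They show that $u$ is close to a M\"obius map and that the bubble hardly translates.

5. \emph{The unstable parameter.} The argument of $-\omega$ is unstable, and we fix it by connectedness.

\begin{rem}[Order of the parameters]
We choose in turn a small absolute constant $\delta$, a small $\epsilon_1$ depending on $\Sigma$, a small radius $r_1$ depending on $v$, a small $\eta$, a large $K$, and finally a small initial scale $\lambda_0$.
\end{rem}

\subsection*{Notation}

Near $x_0$ the metric is $\rho^2|dz|^2$, with $\rho(0)=1$. We fix an auxiliary conformal metric that equals $|dz|^2$ near $x_0$. From now on all balls, pointwise norms and $L^q$ norms refer to it, and $\|\cdot\|$ is the $L^2$ norm. Identities are written in the coordinate $z$. They hold in any isothermal chart with the corresponding factor $\rho$.

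Constants in $\lesssim$ and $O(\cdot)$ may depend on $\Sigma$, $v$, $\delta$, $\epsilon_1$ and $r_1$. They do not depend on $K$ or $\lambda_0$, and dependence on $\eta$ is indicated. The symbol $o(1)$ refers to $\lambda_0\to0$. We fix a smooth nonincreasing $\chi$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$.

Given $(\lambda,a)$, we write
\[
y=\frac{z-a}{\lambda},\qquad \jy^2=1+\frac{\dist(\cdot,a)^2}{\lambda^2},\qquad Q=\frac1{\lambda\jy^2},\qquad L=\log\frac1\lambda,\qquad R=\lambda^{-1/100}.
\]
Both $A\la B$ and $A=O^*(B)$ mean that $|A|\le\lambda^{-C\delta}B$ for an absolute constant $C$, once $\lambda_0$ is small. Only finitely many such $C$ occur, and $\delta$ is chosen so that $\lambda^{-C\delta}\le R^{1/4}$ for all of them.

\subsection*{Organization of the paper}
Section~\ref{s:conj} derives the conjugation identities, and Section~\ref{s:profile} constructs the initial data. Section~\ref{s:trapped} reduces the existence of a trapped solution to two propositions. Section~\ref{s:boot} proves them and completes the proof of Theorem~\ref{thm:main}. The appendix contains a lemma on holomorphic maps.

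\section{Conjugation identities}\label{s:conj}

\subsection{Moving frames}\label{ss:frames}

Identify $\Sp$ with $\C P^1$ so that $u\times$ is multiplication by $i$. Let $\Psi\in\C^2$ be a local unit lift of $u$, and put $\Psi^\perp=(\bar\Psi_2,-\bar\Psi_1)$. Define a real one-form $\alpha$, a complex one-form $\phi$ and a connection $D$ on space-time by
\[
d\Psi=i\alpha\Psi+\phi\Psi^\perp,\qquad D=d-2i\alpha .
\]
Then $\phi=\Psi_2d\Psi_1-\Psi_1d\Psi_2$ represents $\frac12du$, and $D$ represents the pulled-back Levi-Civita connection. For real coordinate directions, $d^2\Psi=0$ gives
\begin{equation}\label{structure}
D_a\phi_b=D_b\phi_a,\qquad[D_a,D_b]=2(\phi_a\bar\phi_b-\phi_b\bar\phi_a).
\end{equation}
We set
\[
\psi=\phi(\partial_z),\quad w=\phi(\partial_\bz),\quad p=\phi(\partial_t),\quad f=D_tw,\quad g=D_tp,
\]
\[
V=4(|\psi|^2-|w|^2),\qquad F=2(p\bar w-\psi\bar p).
\]
By \eqref{structure}, $[D_1,D_2]=-iV$, $[D_t,D_z]=F$ and $[D_t,D_\bz]=-\bar F$. In particular
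\begin{equation}\label{pauli}
4D_\bz D_z=D_jD_j-V,\qquad 4D_zD_\bz=D_jD_j+V .
\end{equation}

\subsection{Conjugation identities}

\begin{prop}[Conjugation identities]\label{p:conj}
A smooth solution of \eqref{SM} satisfies
\begin{gather}
p=4i\rho^{-2}D_zw=4i\rho^{-2}D_\bz\psi,\qquad f=D_\bz p,\qquad D_t\psi=D_zp,\label{c1}\\
g=4i\rho^{-2}(D_zf+Fw),\qquad D_tf=D_\bz g-\bar Fp.\label{c2}
\end{gather}
Consequently
\begin{equation}\label{c3}
D_tf=4iD_\bz(\rho^{-2}D_zf)+\Xi,\qquad\Xi=4iD_\bz(\rho^{-2}Fw)-\bar Fp .
\end{equation}
\end{prop}

\begin{proof}
Equation \eqref{SM} reads $p=i\rho^{-2}D_j\phi_j=2i\rho^{-2}(D_zw+D_\bz\psi)$. The first identity of \eqref{structure} now gives \eqref{c1}. Apply $D_t$ to the formulas for $p$ and $f$ in \eqref{c1} and commute. This gives \eqref{c2}, and hence \eqref{c3}.
\end{proof}

We use \eqref{c1} and \eqref{c2} to define $p$, $f$ and $g$ for a single map.

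\begin{lem}[Local conservation laws]\label{l:local}
For a real test function $\varphi$ independent of time,
\[
\frac d{dt}\int\varphi|\psi|^2=-2\Re\int\partial_z\varphi\,p\bar\psi,\qquad
\frac d{dt}\int\varphi|w|^2=-2\Re\int\partial_\bz\varphi\,p\bar w .
\]
\end{lem}

\begin{proof}
Insert $D_t\psi=D_zp$ and $D_tw=D_\bz p$, and integrate by parts. The remaining terms vanish because $p\,\overline{D_\bz\psi}=p\,\overline{D_zw}$ is purely imaginary.
\end{proof}

\begin{lem}[Energy identity]\label{l:energy}
Let
\[
\cE=\frac12\int\rho^2|g|^2-4\Im\int F\bar pf .
\]
Then
\begin{equation}\label{energy}
|\dot\cE|\lesssim\int|du||p||f||g|+|du||w||g|^2+|p||w||Dp||g|+|p|^2|Dp||f| .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{c2}, $\rho^2D_tg=4i(D_zD_tf+2Ff+w\,\partial_tF)$. Since $D_\bz g=D_tf+\bar Fp$,
\[
\Re\int4i\,\bar g\,D_zD_tf=-\Re\int4i\,D_tf\;\overline{D_\bz g}=4\Im\int F\bar p\,D_tf .
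\]
Moving the time derivative off $f$, we obtain
\[
\dot\cE=-4\Im\int3Ff\bar g+(w\bar g+f\bar p)\,\partial_tF .
\]
Finally $|F|\lesssim|du||p|$, and $\partial_tF=2(g\bar w+p\bar f-\bar pD_zp-\psi\bar g)$ is $O(|du||g|+|p||Dp|)$.
\end{proof}

\subsection{Coercivity}

Let $e$ be a $(0,1)$-form like $w$ or $f$, and let $e'$ be a section like $p$. Integrating \eqref{pauli} with a partition of unity gives
\begin{align}
\|De\|+\|\psi e\|&\lesssim\|D_ze\|+\|we\|+\|e\|,\label{b1}\\
\|De'\|&\lesssim\|D_\bz e'\|+\|\psi e'\|+\|e'\|.\label{b2}
\end{align}
The favorable sign of $|\psi|^2$ in \eqref{b1} is the gain from conjugation. We combine these bounds with Sobolev inequalities through $|\nabla|e||\le|De|$. Kato's inequality, \eqref{pauli} and Proposition~\ref{p:conj} also give, in each chart and in the sense of distributions,
\begin{equation}\label{kato}
-\Delta|w|\le C(|f|+|p|+|w|^3),\qquad-\Delta|p|\le C(|g|+|du|^2|p|).
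\end{equation}

\section{Modified profile}\label{s:profile}

In this section $y=z/\lambda_0$, $N=1+|y|^2$, $L_0=\log(1/\lambda_0)$ and $r_*=\lambda_0^{1/3}$. We rotate the target so that $v(x_0)=0$ in the stereographic coordinate $\Psi_1/\Psi_2$.

Let $\mathbf n=N^{-1/2}(1,y)$, which lifts the bubble $\lambda_0/z$. Its frame data are
\[
\phi^0=-N^{-1}dy,\qquad D^0_{\bar y}=N^{-1}\partial_{\bar y}N,\qquad D^0_y=N\partial_yN^{-1}.
\]
Put
\[
k(\xi)=\xi^{-2}\int_0^\xi\frac{\xi'\,d\xi'}{(1+\xi')^2},\qquad
W=Ny^2k(|y|^2),\qquad Z=\frac yN\int_0^{|y|^2}(1+\xi)^2k(\xi)\,d\xi .
\]
These functions are smooth, and differentiation shows that
\begin{equation}\label{chain}
D^0_{\bar y}Z=W,\qquad D^0_yW=y/N,\qquad D^0_{\bar y}(y/N)=0 .
\end{equation}
For $s\in[-1,1]$ let
\[
\zeta=\tfrac i4e^{is}\lambda_0Z(y),\qquad\Psi=\frac{\mathbf n+\zeta\mathbf n^\perp}{\sqrt{1+|\zeta|^2}},\qquad U=\frac{\Psi_1}{\Psi_2}=\frac{1+\zeta\bar y}{y-\zeta}.
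\]
Define $u_0^s=U$ for $|z|\le r_*$ and $u_0^s=v$ outside $B(x_0,2r_*)$. In between, use $\chi(|z|/r_*)U+(1-\chi(|z|/r_*))v$ in the stereographic coordinate.

\begin{lem}[Properties of the profile]\label{l:profile}
The following bounds hold uniformly in $s$. For $|z|\le r_*$,
\[
\psi=-\frac1{\lambda_0N}+O(L_0),\qquad w=O(L_0),\qquad p=-\frac{e^{is}y}{\lambda_0N}+O(L_0^2).
\]
Elsewhere $|du_0^s|\lesssim L_0$. Moreover $\|p\|\lesssim L_0$ and $\|g\|\lesssim\lambda_0^{-1}$.
\end{lem}

\begin{proof}
We have $d\mathbf n=i\alpha^0\mathbf n+\phi^0\mathbf n^\perp$ and $d\mathbf n^\perp=-i\alpha^0\mathbf n^\perp-\bar\phi^0\mathbf n$. Hence
\[
\phi=\frac{\phi^0+D^0\zeta+\zeta^2\bar\phi^0}{1+|\zeta|^2},\qquad
\alpha=\alpha^0+\frac{\Im(2\bar\zeta\phi^0+\bar\zeta D^0\zeta)}{1+|\zeta|^2}.
\]
Let $\hat r=\lambda_0N^{1/2}$ and $l=\log(2+|y|)$. On $|z|\le2r_*$, write $\mathrm O(h)$ for a quantity whose $j$-th derivatives are $O_j(h\hat r^{-j})$ for all $j$. Then
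\[
\zeta=\mathrm O(\hat rl),\quad\phi^0=\mathrm O(\lambda_0\hat r^{-2}),\quad\alpha^0=\mathrm O(\hat r^{-1}),\quad\alpha-\alpha^0=\mathrm O(l),\quad\rho-1=\mathrm O(\hat r).
\]
Using \eqref{chain} and \eqref{c1}, we find successively
\[
\psi=-\frac1{\lambda_0N}+\mathrm O(l),\qquad w=\tfrac i4e^{is}W+\mathrm O(\hat rl^2),
\]
\[
p=-\frac{e^{is}y}{\lambda_0N}+\mathrm O(l^2),\qquad f=\mathrm O(l^2/\hat r).
\]
Also $W=\mathrm O(l)$, so \eqref{c2} gives $|g|\lesssim l^2\hat r^{-2}$. This proves the claims on $|z|\le r_*$.

On $r_*\le|z|\le2r_*$, both $U$ and $v$ are $\mathrm O(r_*L_0)$. There we get $|du_0^s|\lesssim L_0$, $|p|\lesssim L_0r_*^{-1}$ and $|g|\lesssim L_0r_*^{-3}$. This annulus contributes $O(L_0)$ to $\|p\|$ and $O(L_0\lambda_0^{-2/3})$ to $\|g\|$. The rest of $\Sigma$ contributes $O(1)$.
\end{proof}

It follows that $E[u_0^s]=E[v]+4\pi+o(1)$ and $\deg u_0^s=\deg v+1$. This is the first assertion of Theorem~\ref{thm:main}.

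\section{Trapped solutions}\label{s:trapped}

\subsection{Decomposition of solutions}

Let $\vartheta_0=\chi(|y|)$, and let $\vartheta_j=y_j\chi(|y|)$ for $j=1,2$. We call $(\lambda,a)$ \emph{parameters} of a map if
\begin{equation}\label{orth}
\int\vartheta_j\Big(\frac{z-a}\lambda\Big)|\psi|^2\,dx=\int\vartheta_j(y)\jy^{-4}\,dy,\qquad j=0,1,2 .
\end{equation}

\begin{lem}[Decomposition]\label{l:decomp}
There is $c>0$ with the following property. Suppose that $\big||\psi|-Q_{\lambda',a'}\big|\le\epsilon/\lambda'$ on $B(a',4\lambda')$, with $\epsilon$ small. Then \eqref{orth} has exactly one solution with $|\lambda/\lambda'-1|+|a-a'|/\lambda'\le c$, and for it this quantity is $O(\epsilon)$. The solution is a $C^1$ function of $|\psi|^2$.
\end{lem}

\begin{proof}
Rescale to $(\lambda',a')=(1,0)$. If $|\psi|=Q_{1,0}$, then $(1,0)$ solves \eqref{orth}. By parity the Jacobian there is diagonal. Up to sign its entries are
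\begin{equation}\label{jac}
\int y\cdot\nabla\vartheta_0\,\jy^{-4}<0,\qquad\int\partial_j\vartheta_j\,\jy^{-4}=-\int\vartheta_j\,\partial_j\jy^{-4}>0 .
\end{equation}
Changing $|\psi|^2$ by $O(\epsilon)$ changes the left side of \eqref{orth} by $O(\epsilon)$ in $C^2$. The implicit function theorem applies.
\end{proof}

Given the parameters, define
\begin{equation}\label{omega}
\Omega=\int\chi\Big(\frac{|y|}R\Big)\,p\,\overline{(z-a)\psi}\,dx,\qquad
\Lambda=\int\chi\Big(\frac{|y|}R\Big)\frac{|y|^2}{\jy^4}\,dy,\qquad\omega=-\frac\Omega{\lambda^2\Lambda}.
\end{equation}
Note that $\Lambda\sim L$ and $|\lambda\partial_\lambda\Lambda|\lesssim1$. We also put
\[
\Theta=\arg(-\omega),\qquad S=\lambda|\omega|^2,\qquad\cG=\|g\|+S .
\]

Let $\epsilon_1\le1/100$ be a small constant, fixed in Lemma~\ref{l:rough}. Choose $r_1$ so that $\int_{B(x,4r_1)}|dv|^2\le\epsilon_1/2$ for every $x$. Let $\mathcal O$ be the set of smooth maps with $E<E[v]+5\pi$ which have parameters satisfying
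\begin{equation}\label{init1}
\begin{gathered}
|\lambda/\lambda_0-1|+|a|/\lambda_0<\lambda_0^{1/2},\qquad\big\||\psi|-Q\big\|_{L^\infty}+\|w\|_{L^\infty}<\lambda^{-1/2},\\
\tfrac12<\lambda|\omega|<2,\qquad\|p\|<\lambda^{-\delta},\qquad\|g\|<C_0S,
\end{gathered}
\end{equation}
and for which, with $B_0=B(x_0,\lambda_0^{1/2})$,
\begin{equation}\label{init2}
\sup_x\Big(\int_{B(x,4r_1)}|w|^2+\int_{B(x,4r_1)\setminus B_0}|\psi|^2\Big)<\epsilon_1,\qquad\int_{B_0}|\psi|^2<\pi+\epsilon_1 .
\end{equation}
These conditions are open in the $H^4$ topology.

By Lemmas~\ref{l:profile} and \ref{l:decomp}, $u_0^s$ has parameters within relative distance $O(\lambda_0L_0)$ of $(\lambda_0,0)$. Inserting Lemma~\ref{l:profile} into \eqref{omega} gives $\omega=-e^{is}\lambda_0^{-1}(1+o(1))$. Hence $u_0^s\in\mathcal O$ for a constant $C_0$ independent of $K$ and $\lambda_0$. By compactness we can choose $\varepsilon'$ so that every curve in Theorem~\ref{thm:main} satisfies
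\begin{equation}\label{curve}
\tilde u_0^s\in\mathcal O,\qquad|\Theta(\tilde u_0^s)-s|<\tfrac1{10}.
\end{equation}

\subsection{Existence of trapped solutions}

Take a solution with datum in $\mathcal O$, and continue its parameters in time by Lemma~\ref{l:decomp}. We call it \emph{trapped} on an interval starting at $0$ if, on that interval,
\begin{gather}
\lambda\le2\lambda_0,\qquad|a|\le\lambda_0^{1/2},\qquad\int_0^t(1+\|p\|)\,dt'\le\lambda_0^{1/2},\label{B1}\\
\big\||\psi|-Q\big\|_{L^\infty}+\|w\|_{L^\infty}\le\lambda^{-2/3},\label{B2}\\
\|p\|\le\lambda^{-3\delta},\qquad\lambda^\delta\le\lambda|\omega|\le\lambda^{-\delta},\qquad\|g\|\le KS,\label{B3}\\
|\Theta|\le\pi/4.\label{B4}
\end{gather}

\begin{prop}[Main bootstrap]\label{p:boot}
If a solution is trapped on $[0,t_1]$, then all inequalities in \eqref{B1}--\eqref{B3} are strict on $[0,t_1]$.
\end{prop}

Fix a curve satisfying \eqref{curve}. Let $\mathcal I_\pm$ be the set of $s$ for which either $\pm\Theta(0)\ge\pi/4$, or the solution reaches $\Theta=\pm\pi/4$ while it is trapped.

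\begin{prop}[The sets $\mathcal I_\pm$]\label{p:sets}
The sets $\mathcal I_\pm$ are disjoint, nonempty and open in $[-1,1]$.
\end{prop}

Assume these two propositions. Since $[-1,1]$ is connected, some $s$ lies in neither set. By Proposition~\ref{p:boot} and continuity, the corresponding solution is trapped on its whole lifespan. Section~\ref{ss:final} shows that it has the properties listed in Theorem~\ref{thm:main}.

\section{Main bootstrap}\label{s:boot}

Throughout this section the solution is trapped. By \eqref{B3}, the quantities $|\omega|$, $S$ and $\cG$ all equal $\lambda^{-1}$ up to factors $\lambda^{\pm C\delta}$.

\subsection{Rough bounds}

By Lemma~\ref{l:local} and \eqref{B1}, local energies at scale $r_1$ vary by $O(\lambda_0^{1/2})$. So \eqref{init2} gives
\begin{equation}\label{locen}
\begin{gathered}
\sup_x\int_{B(x,r_1)}|w|^2\le2\epsilon_1,\qquad\int_{B(x_0,2r_1)}|\psi|^2\le\pi+3\epsilon_1,\\
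\int_{B(x,r_1/4)}|\psi|^2\le2\epsilon_1\quad\text{if }\dist(x,x_0)\ge r_1 .
\end{gathered}
\end{equation}
Let $q=1/\delta$ and $1/q_*=1/2-\delta$.

\begin{lem}\label{l:rough}
We have
\begin{gather}
\|w\|_{L^\infty}+\|p\|_{L^{q_*}}\la1,\qquad\|f\|\la\lambda^{-1/2},\qquad\|f\|_{L^q}+\|Dp\|\la\lambda^{-1},\label{r1}\\
|du|+|p|\la(\lambda\jy)^{-1}+\lambda^{-2/3}.\label{r2}
\end{gather}
\end{lem}

\begin{proof}
By \eqref{b1} and \eqref{c1}, $\|Dw\|^2\lesssim\|p\|^2+\|w\|_{L^4}^4+1$. The localized Ladyzhenskaya inequality \cite{Str} and \eqref{locen} give
\[
\|w\|_{L^4}^4\le C\epsilon_1(\|Dw\|^2+r_1^{-2}\|w\|^2),
\]
with $C$ depending only on $\Sigma$. For small $\epsilon_1$ we obtain $\|Dw\|\la1$. Hence $\|w\|_{L^6}+\|w\|_{L^q}\la1$.

Next, $\|du\|_{L^\infty}\lesssim\lambda^{-1}$ by \eqref{B2}. So \eqref{c2} and $f=D_\bz p$ yield
\begin{equation}\label{fbound}
\|D_zf\|\la\lambda^{-1}(1+\|w\|_{L^\infty}),\qquad\|f\|^2\lesssim\|p\|\,\|D_zf\| .
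\end{equation}
With \eqref{B2} this gives $\|f\|\la\lambda^{-5/6}$. Apply the sub-mean value inequality for \eqref{kato} on balls of radius $\lambda$:
\[
\|w\|_{L^\infty}\lesssim\lambda^{-2/q}\|w\|_{L^q}+\lambda\big\||f|+|p|+|w|^3\big\|\la1 .
\]
Now \eqref{fbound} gives $\|f\|\la\lambda^{-1/2}$. Then \eqref{b1} and \eqref{b2} give $\|Df\|+\|Dp\|\la\lambda^{-1}$. The Gagliardo--Nirenberg inequality completes \eqref{r1}.

The bound on $du$ in \eqref{r2} follows from \eqref{B2}. For $p$, fix a point and let $r=\frac12\min(\lambda\jy,\lambda^{2/3})$. On the ball of radius $r$ about this point, $|du|\lesssim1/r$. The local maximum principle for \eqref{kato} then gives $|p|\lesssim r^{-1}\|p\|+r\|g\|\la r^{-1}$ at its center.
\end{proof}

\subsection{Shape of the bubble}

For a holomorphic map $G$ into $\C P^1$, write $G^\#=|G'|/(1+|G|^2)$.

\begin{lem}\label{l:shape}
On all of $\Sigma$ we have $\big||\psi|-Q\big|\la\lambda^{-1/2}$.
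\end{lem}

\begin{proof}
Put $\ell=\lambda^{1/2}$.

\textbf{Step 1.} \emph{Reduction to a holomorphic map.} We use a form of the Carleman similarity principle (compare \cite{FHS}). Let $B$ be a coordinate disc of radius comparable to $\ell$, and let $\varphi$ be a cutoff equal to $1$ on $B$ and supported in $2B$.

The matrix $Y=w\,\Psi^\perp\Psi^*$ does not depend on the lift. It satisfies $Y\Psi=w\Psi^\perp$, $|Y|\la1$ and $|\partial_zY|\lesssim|p|+|w||du|$. By \eqref{r2} and the Calder\'on--Zygmund inequality, $\|\nabla(\varphi Y)\|_{L^4}\la\lambda^{-1/2}$.

Let $\mathcal C$ be the Cauchy transform. For $h$ supported in $2B$,
\[
\|\mathcal Ch\|_{L^\infty}\lesssim\ell\|h\|_{L^\infty},\quad\|\nabla\mathcal Ch\|_{L^4}\lesssim\|h\|_{L^4},\quad\|\nabla\mathcal Ch\|_{L^\infty}\lesssim\ell^{1/2}\|\nabla h\|_{L^4}.
\]
So $\Gamma=I+\mathcal C(\varphi Y\Gamma)$ has a solution by contraction, with $|\Gamma-I|\la\ell$ and $|\nabla\Gamma|\la\lambda^{-1/4}$. On $B$ we have $\partial_\bz\Gamma=Y\Gamma$, so $\partial_\bz(\Gamma^{-1}\Psi)$ is a multiple of $\Gamma^{-1}\Psi$. Thus $G=[\Gamma^{-1}\Psi]$ is holomorphic on $B$. Since $\psi=\det(\partial_z\Psi,\Psi)$,
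\begin{equation}\label{psiG}
|\psi|=(1+O^*(\ell))G^\#+O^*(\lambda^{-1/4}).
\end{equation}
In particular $\big||\psi|-G^\#\big|\la\lambda^{-1/2}$, and $\int_B(G^\#)^2=\int_B|\psi|^2+o(1)$.

\textbf{Step 2.} \emph{Near the bubble.} Take $B=B(a,\ell)$. By \eqref{locen}, $\int_B(G^\#)^2\le\frac32\pi$. By Lemma~\ref{l:hol}, rescaled to $B$, either $|\psi|\la\lambda^{-1/2}$ on $B(a,\ell/8)$, or
\[
\big||\psi|-Q_{\lambda',a'}\big|\la\lambda^{-1/2}\quad\text{on }B(a,\ell/8)
\]
for some $(\lambda',a')$. The first alternative contradicts \eqref{B2}. In the second, \eqref{B2} shows that $Q_{\lambda',a'}/Q=1+o(1)$ on $B(a,\lambda)$. The reciprocals of these two functions are quadratic polynomials, so $|\lambda'/\lambda-1|+|a'-a|/\lambda=o(1)$. Lemma~\ref{l:decomp} improves this to $O^*(\lambda^{1/2})$. Hence $|Q_{\lambda',a'}-Q|\la\lambda^{-1/2}$.

\textbf{Step 3.} \emph{Away from the bubble.} Let $x\notin B(a,\ell/8)$ and $B=B(x,\ell/16)$. By \eqref{B2}, $\int_{B(a,\lambda^{3/4})}|\psi|^2=\pi+o(1)$, and this ball does not meet $B$. So \eqref{locen} gives $\int_B(G^\#)^2\le\pi/2$. Lemma~\ref{l:hol} and \eqref{psiG} then give $|\psi(x)|\la\lambda^{-1/2}$. Also $Q(x)\lesssim1$.
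\end{proof}

\subsection{Sharp bounds near the bubble}

We call $\{|y|\le2R\}$ the \emph{core}. The next bounds lose no power of $\lambda$ there, and their constants do not involve $K$.

\begin{lem}\label{l:sharp}
In the core, $|du|\sim|\psi|\sim Q$ and
\begin{equation}\label{s1}
|p+\omega(z-a)\psi|\le R^{-1/2}|\omega|\jy^{-1},\qquad|w|\lesssim\lambda|\omega|\jy .
\end{equation}
In particular $|p|\lesssim|\omega|\jy^{-1}$ in the core. Outside the core, $|du|+|p|\la(\lambda R)^{-1}$. Moreover
\begin{equation}\label{s2}
\|Dp\|\lesssim|\omega|,\qquad\|Fw\|\lesssim S,\qquad\|Df\|+\|\psi f\|\lesssim\cG .
\end{equation}
\end{lem}

\begin{proof}
The exterior bound is contained in \eqref{r2}. For $|y|\le4R^2$, Lemma~\ref{l:shape} gives
\begin{equation}\label{rel}
|\psi|=Q\,(1+O^*(\lambda^{1/2}R^4)).
\end{equation}
Together with \eqref{r1}, this shows $|du|\sim|\psi|\sim Q$ in the core.

\textbf{Step 1.} \emph{The velocity is almost holomorphic.} On $|y|\le4R^2$ the function $H=p/(\lambda\psi)$ does not depend on the lift. By \eqref{r2}, $|H|\la\lambda^{-1}\jy$. By \eqref{c1},
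\[
|\partial_{\bar y}H|=\Big|\frac f\psi-\frac{p\,D_\bz\psi}{\psi^2}\Big|\lesssim\lambda\jy^2|f|+\lambda^2\jy^4|p|^2 .
\]
The $L^q(dy)$ norm of the right side is $O^*(R^4)$ by Lemma~\ref{l:rough}. Subtracting its Cauchy transform, we get $H=H^{\rm hol}+O^*(R^6)$. Here $H^{\rm hol}$ is holomorphic and $O^*(\lambda^{-1}R^2)$. Cauchy's estimates give constants $H_0$ and $H_1$, with $H_1=O^*(\lambda^{-1})$, such that
\[
H=H_0+H_1y+O^*(\lambda^{-1}R^{-2}\jy^2),\qquad|y|\le2R^2 .
\]

\textbf{Step 2.} \emph{The translation speed $H_0$.} Let $\varphi=\chi(|y|/R^2)$. By \eqref{c1} and integration by parts,
\[
\int\varphi\rho^2p\bar\psi\,dx=-4i\int\partial_z\varphi\,w\bar\psi\,dx-4i\int\varphi\,w\,\overline{D_\bz\psi}\,dx .
\]
The two terms on the right are $O^*(R^{-2})$ and $O^*(\lambda R^2)$. The left side equals $\lambda\int\varphi\rho^2H(\lambda|\psi|)^2dy$. By \eqref{rel} and the mean value property of $H^{\rm hol}$, it is
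\[
\lambda\rho(a)^2H_0\int\varphi\jy^{-4}dy+O^*(\lambda^{1/2}R^4).
\]
Hence $H_0=O^*(\lambda^{-1}R^{-2})$, and
\[
p=H_1(z-a)\psi+O^*(\lambda^{-1}R^{-2}),\qquad|y|\le2R^2 .
\]
Inserting this into \eqref{omega} gives $H_1=-\omega+O^*(\lambda^{-1}R^{-1})$. The first bound in \eqref{s1} follows.

\textbf{Step 3.} \emph{The bound on $w$.} The function $\Phi=\bar w\psi$ represents the Hopf differential. In the core, \eqref{c1} gives
\[
|\partial_\bz\Phi|\lesssim|p||du|\lesssim|\omega|\lambda^{-1}\jy^{-3}.
\]
On $|y|=2R$ we have $|\Phi|\la\lambda^{-1}R^{-2}$. The Cauchy--Pompeiu formula therefore gives $|\Phi|\lesssim|\omega|\jy^{-1}$ for $|y|\le R$. This is the second bound in \eqref{s1} on that set. For $|y|\ge R$, that bound follows from $\|w\|_{L^\infty}\la1$.

\textbf{Step 4.} \emph{The integral bounds.} In the core, $|\psi p|\lesssim|\omega|\lambda^{-1}\jy^{-3}$ and $|Fw|\lesssim|\omega|^2\jy^{-2}$. Outside the core, both have $L^2$ norm $O^*((\lambda R)^{-1})$. So $\|\psi p\|\lesssim|\omega|$ and $\|Fw\|\lesssim S$. The other two bounds in \eqref{s2} follow from \eqref{b1}, \eqref{b2}, \eqref{c2} and $\|f\|+\|wf\|\la\lambda^{-1/2}$.
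\end{proof}

\subsection{Modulation estimates}

\begin{lem}\label{l:mod}
We have
\begin{gather}
\Big|\frac{\dot\lambda}\lambda-\Re\omega\Big|+\frac{|\dot a|}\lambda\lesssim R^{-1/2}|\omega|,\label{m1}\\
|\dot\omega+\omega^2|\lesssim KL^{-1/2}|\omega|^2 .\label{m2}
\end{gather}
\end{lem}

\begin{proof}
Differentiate \eqref{orth}, using Lemma~\ref{l:local} and \eqref{s1}. Viewing complex numbers as vectors, we obtain
\[
\int\Big[\Big(\omega-\frac{\dot\lambda}\lambda\Big)y-\frac{\dot a}\lambda\Big]\cdot(\nabla\vartheta_j)(y)\,|\psi|^2dx=O(R^{-1/2}|\omega|).
\]
By \eqref{rel}, we may replace $|\psi|^2dx$ with $\jy^{-4}dy$, at the cost of a relative error $O^*(\lambda^{1/2}R^4)$. The rotation field $i(\Im\omega)y$ then contributes nothing. Now \eqref{jac} gives \eqref{m1}.

For \eqref{m2}, let $\varphi=\chi(|y|/R)\,\overline{(z-a)}$. By \eqref{c1},
\[
\partial_t(p\bar\psi)=g\bar\psi+p\,\overline{D_zp}=g\bar\psi+\partial_\bz|p|^2-f\bar p .
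\]
Therefore
\[
\dot\Omega=-\int\partial_\bz\varphi\,|p|^2+\int\varphi g\bar\psi-\int\varphi f\bar p+\int\partial_t\varphi\,p\bar\psi .
\]
We estimate the four terms with Lemma~\ref{l:sharp}.
\begin{itemize}
\item The first equals $-\lambda^2|\omega|^2(\Lambda+O(1))$, since $\partial_\bz\varphi=\chi(|y|/R)+O(\mathbf 1_{R\le|y|\le2R})$.
\item The second is $O(\lambda\Lambda^{1/2}\|g\|)=O(K\lambda^2|\omega|^2\Lambda^{1/2})$ by the Cauchy--Schwarz inequality.
\item The third is $O^*(\lambda R\|f\|)=O^*(\lambda^{1/2}R)$, which is smaller than $\lambda^2|\omega|^2$.
\item The fourth is $O(\lambda^2|\omega|^2)$ by \eqref{m1}.
\end{itemize}
Since $\omega=-\Omega/(\lambda^2\Lambda)$ and $|\dot\Lambda|\lesssim|\omega|$, we conclude that
\[
\dot\omega=|\omega|^2-2\omega\Re\omega+O(KL^{-1/2}|\omega|^2).
\]
Finally $|\omega|^2-2\omega\Re\omega=-\omega^2$.
\end{proof}

By \eqref{B4}, $-\Re\omega\ge|\omega|/\sqrt2$. So for small $\lambda_0$, Lemma~\ref{l:mod} implies
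\begin{equation}\label{mono}
\dot L\ge\tfrac12|\omega|,\qquad\dot S\ge\tfrac12|\omega|S,\qquad|\dot\omega|\le2|\omega|^2 .
\end{equation}

\subsection{Local virial control and modified energy inequality}

Let $\mu(r)=1$ for $r\le e$, and $\mu(r)=\chi(\eta\log\log r)$ for $r\ge e$. This function is smooth and compactly supported, and it equals $1$ for $r\le1/\eta$. Moreover
\begin{equation}\label{mu}
|(r\partial_r)^j\mu|\lesssim\eta\,(\log r)^{-j}\,\mathbf 1_{r\ge e},\qquad j=1,2,3 .
\end{equation}
The slow cutoff is needed because Hardy's inequality holds in two dimensions only with a logarithm. Let $X$ be the vector field $\mu(|y|)(z-a)$, and put
\[
\cV=\Im\int\bar f\,X\cdot Df,\qquad\cD^2=\int\mu(|y|)\,|Df|^2 .
\]

\begin{lem}[Local virial control]\label{l:virial}
We have $|\cV|\le C_\eta\lambda^2\cG^2$ and
\[
\dot\cV\ge\tfrac12\cD^2-C\eta\,\cG^2-C_\eta S\cG .
\]
\end{lem}

\begin{proof}
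Let $\mathcal B$ be the ball about $a$ of twice the radius of $\operatorname{supp}X$. It has radius $O_\eta(\lambda)$, so it lies in the core. By \eqref{s2},
\begin{equation}\label{floc}
\lambda^{-1}\|f\|_{L^2(\mathcal B)}+\|Df\|\lesssim_\eta\cG .
\end{equation}
This gives the bound on $\cV$.

The operator $\cA=X\cdot D+\frac12\dv X$ is skew-adjoint, and $\cV=\Im\int\bar f\cA f$. Hence
\[
\dot\cV=2\Im\int\overline{D_tf}\,\cA f+\Im\int\bar f\,[D_t,\cA]f .
\]
We have $|\partial_tX|\lesssim_\eta\lambda|\omega|$ and $|X||F|\lesssim_\eta|\omega|$, so the last term is $O_\eta(\lambda^2|\omega|\cG^2)$. Put $\theta=\rho^{-2}-\rho(a)^{-2}$. By \eqref{c3} and \eqref{pauli},
\[
D_tf=i\rho(a)^{-2}(D_jD_j-V)f+4iD_\bz(\theta D_zf)+\Xi .
\]
We treat the three terms in turn.

\textbf{Step 1.} \emph{Repulsivity.} Integrate by parts and use $[D_1,D_2]=-iV$. The first term contributes $\rho(a)^{-2}$ times
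\[
\int2\partial_jX_k\Re(\overline{D_jf}D_kf)-\tfrac12(\Delta\dv X)|f|^2-(X\cdot\nabla V)|f|^2+2V\Im(\bar f\,X^\perp\!\cdot Df),
\]
where $X^\perp=(-X_2,X_1)$. We make three reductions.

First, $V=4Q^2+O^*(\lambda^{-3/2})$ by Lemma~\ref{l:shape}. Move the derivative off $V-4Q^2$ in the third term and use \eqref{floc}. Replacing $V$ with $4Q^2$ then costs $O^*(\lambda^{1/2}\cG^2)$.

Second, $\partial_jX_k=\mu\delta_{jk}+O(\eta)$ by \eqref{mu}.

Third, \eqref{mu} and the logarithmic Hardy inequality give
\[
\int|\Delta\dv X||f|^2\lesssim\eta\int_{\mathcal B\cap\{|y|\ge e\}}\frac{|f|^2}{|z-a|^2\log^2|y|}\lesssim\eta\big(\|Df\|^2+\|\psi f\|^2\big)\lesssim\eta\,\cG^2 .
\]

What remains is at least
\[
\int\mu\Big(2|Df|^2+\frac{16|y|^2}{\lambda^2\jy^6}|f|^2-\frac{8|y|}{\lambda\jy^4}|f||Df|\Big)\ge\int\mu|Df|^2 ,
\]
because
\[
\frac{8|y|}{\lambda\jy^4}|f||Df|\le|Df|^2+\frac{16|y|^2}{\lambda^2\jy^8}|f|^2 .
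\]
Also $\rho(a)^{-2}\ge\frac12$.

\textbf{Step 2.} \emph{The metric.} The second term contributes
\[
8\Re\int\theta\,\overline{D_zf}\,[D_z,\cA]f-4\int(X\cdot\nabla\theta)|D_zf|^2 .
\]
On $\mathcal B$ we have $|\theta|+|X\cdot\nabla\theta|\lesssim_\eta\lambda$ and $|[D_z,\cA]f|\lesssim_\eta|Df|+\lambda^{-1}|f|$. So this contribution is $O_\eta(\lambda\cG^2)$.

\textbf{Step 3.} \emph{The source.} On $\mathcal B$, Lemma~\ref{l:sharp} gives
\[
|p|\lesssim|\omega|,\qquad|w|\lesssim_\eta\lambda|\omega|,\qquad|F|\lesssim|\omega|/\lambda .
\]
By \eqref{c1}, $|\partial_\bz F|\lesssim|du||Dp|+|p|^2$. Applying \eqref{b1} to a cutoff of $w$ supported in $\mathcal B$ shows that $\|Dw\|_{L^2(\operatorname{supp}X)}\lesssim_\eta\lambda|\omega|$. With $\|Dp\|\lesssim|\omega|$, these bounds give
\[
\|\Xi\|_{L^2(\operatorname{supp}X)}\lesssim_\eta|\omega|^2 .
\]
Since $\|\cA f\|\lesssim_\eta\lambda\cG$, the source contributes $O_\eta(S\cG)$.

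All errors that carry a positive power of $\lambda$ are at most $\eta\cG^2$ for small $\lambda_0$.
\end{proof}

Define the modified energy
\[
\cF=\cE-\eta^{-1/2}|\omega|\,\cV .
\]

\begin{prop}[Modified energy inequality]\label{p:energy}
For small $\eta$ there is $C_1$, independent of $K$, such that
\[
\cF+C_1S^2\sim\cG^2,\qquad\dot\cF\le|\omega|\big(\tfrac12\cF+C_1S^2\big).
\]
\end{prop}

\begin{proof}
By Lemma~\ref{l:sharp}, in the core we have
\[
|du||p|\lesssim\frac{|\omega||\psi|}{\jy},\qquad|du||w|\lesssim\frac{|\omega|}{\jy},\qquad|p||w|\lesssim S,\qquad|p|^2\lesssim S|\psi| .
\]
The core contributes $O(S\|\psi f\|)$ to $\int F\bar pf$. By H\"older's inequality and \eqref{r1}, the exterior contributes $O^*(\lambda^{-2}R^{-1})$, which is at most $S^2$. Hence
\[
\cF=\tfrac12\|\rho g\|^2+O(S\cG)+o(1)\cG^2 .
\]
So $\cF+CS^2\sim\cG^2$, with constants independent of $\eta$.

We turn to \eqref{energy}. Outside the core, bound one factor $|du|$ or $|p|$ in each term by $O^*((\lambda R)^{-1})$. Bound the other factors by \eqref{r1}, pairing $\|p\|_{L^{q_*}}$ with $\|f\|_{L^q}$. The total is $O^*(\lambda^{-3}R^{-1})$, which is at most $|\omega|S^2$. In the core, the four pointwise bounds above and \eqref{s2} apply. Altogether,
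\[
|\dot\cE|\lesssim|\omega|\,\cG\,\big(\|\jy^{-1}g\|_{L^2(\text{core})}+S\big).
\]
By \eqref{c2} and \eqref{s2}, $\|g\|_{L^2(|y|\le1/\eta)}\lesssim\cD+S$. On the rest of the core, $\jy^{-1}\le\eta$. Therefore
\[
|\dot\cE|\lesssim|\omega|\,\cG\,(\cD+\eta\cG+S).
\]

By \eqref{mono}, the term in which the time derivative falls on $|\omega|$ is $O_\eta(\lambda^2|\omega|^2\cG^2)=o(1)|\omega|\cG^2$. Lemma~\ref{l:virial} now gives
\begin{align*}
\dot\cF&\le|\omega|\Big(C\cG\cD-\tfrac12\eta^{-1/2}\cD^2+C\eta^{1/2}\cG^2+C_\eta S\cG\Big)\\
&\le|\omega|\big(C\eta^{1/2}\cG^2+C_\eta S^2\big).
\end{align*}
We fix $\eta$ so small that $C\eta^{1/2}\cG^2\le\frac12\cF+O(S^2)$.
\end{proof}

\subsection{Closing the bootstrap}

\begin{proof}[Proof of Proposition~\ref{p:boot}]
Whenever $\cF\ge0$, Proposition~\ref{p:energy} and \eqref{mono} give
\[
\frac d{dt}\frac\cF{S^2}\le|\omega|\Big(C_1-\frac12\frac\cF{S^2}\Big).
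\]
At $t=0$, $\cF/S^2$ is bounded independently of $K$, by \eqref{init1}. It therefore stays so, and $\|g\|\lesssim S$. Taking $K$ large improves the last bound in \eqref{B3}.

By Lemma~\ref{l:mod} and \eqref{mono},
\[
\Big|\frac d{dt}\log(\lambda|\omega|)\Big|\lesssim KL^{-1/2}|\omega|\lesssim KL^{-1/2}\dot L .
\]
Integration gives
\begin{equation}\label{speed}
|\log(\lambda|\omega|)|\lesssim KL^{1/2}.
\end{equation}
This improves the bounds on $\lambda|\omega|$ for small $\lambda_0$.

Next, $\frac d{dt}\|p\|\le\|g\|\le K\lambda^{-\delta}|\omega|\le2K\lambda^{-\delta}\dot L$. Hence $\|p\|\lesssim K\lambda^{-\delta}$, which improves the bound on $\|p\|$. Lemmas~\ref{l:rough} and \ref{l:shape} improve \eqref{B2}.

Finally, $-\dot\lambda\ge\frac12\lambda|\omega|\ge\frac12\lambda^\delta$, and $|\dot a|\le-\dot\lambda$ by \eqref{m1}. So $\lambda\le\lambda(0)$, $|a|\lesssim\lambda_0$, and $\int_0^t(1+\|p\|)\lesssim\lambda_0^{1-4\delta}$. This improves \eqref{B1}.
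\end{proof}

\subsection{Existence of the special parameter}

\begin{proof}[Proof of Proposition~\ref{p:sets}]
By \eqref{m2}, a trapped solution satisfies
\[
\dot\Theta=\Im\frac{\dot\omega}\omega=|\omega|\big(\sin\Theta+o(1)\big).
\]
Thus $\Theta$ crosses $\pm\pi/4$ transversally and outward. The solution stops being trapped at the first such time, so the two sets are disjoint. At that time \eqref{B1}--\eqref{B3} are strict, by Proposition~\ref{p:boot}. By continuous dependence, nearby solutions leave through the same side, so both sets are open. By \eqref{curve}, $\pm1\in\mathcal I_\pm$.
\end{proof}

\subsection{Blow-up of trapped solutions}\label{ss:final}

\begin{proof}[End of the proof of Theorem~\ref{thm:main}]
Let $u$ be trapped on its whole lifespan $[0,T)$. By \eqref{B1}, $T\le\lambda_0^{1/2}<\varepsilon$. The function $\lambda$ is decreasing. Suppose it had a positive limit. Then $\|du\|_{L^\infty}$, $\|p\|$ and $\|Dp\|$ would be bounded, and elliptic regularity would bound $\|du\|_{H^2}$. This contradicts $T<\infty$. Hence $\lambda\to0$. By \eqref{B2}, $\|du\|_{L^\infty}\sim\lambda^{-1}$. Since $|\dot a|\le-\dot\lambda$, the center converges to some $a_*$, and $|a-a_*|\le\lambda$.

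(1) By \eqref{m2}, $\frac d{dt}(1/\omega)=1+O(KL^{-1/2})$. Also $1/\omega\to0$ by \eqref{B3}. So $|\omega|^{-1}\sim T-t$, and \eqref{speed} gives the rate.

(2) Let $t_n\uparrow T$. The maps $u(t_n,a+\lambda y)$ are uniformly Lipschitz, so a subsequence converges locally uniformly to some $G$. Since $\lambda\|w\|_{L^\infty}\to0$, $G$ is holomorphic. The pulled-back area forms converge weakly, so Lemma~\ref{l:shape} gives $G^\#=\jy^{-2}$. Thus $G\circ\Pi^{-1}$ is an orientation preserving local isometry of $\Sp$, hence a rotation. The sequence was arbitrary, so (2) follows.

(3) Away from any fixed ball about $a_*$, we have $|du|\la\lambda^{-1/2}$ for $t$ near $T$. Applying \eqref{b2} to a cutoff of $p$ shows that $\partial_tu$ has $H^1$ norm $O^*(\lambda^{-1/2})$ there. This is integrable in time, so $u(t)$ converges in $H^1_{\rm loc}(\Sigma\setminus\{a_*\})$.

By Lemma~\ref{l:local}, the energy densities converge weakly to a measure $\nu$. It remains to compute $\nu(\{a_*\})$. Fix $t$ near $T$, and let $\varphi=\chi(|z-a_*|/\lambda(t)^{2/3})$. By Lemmas~\ref{l:rough} and \ref{l:shape}, at time $t$,
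\[
4\int\varphi(|\psi|^2+|w|^2)=4\pi+O^*(\lambda(t)^{1/3}).
\]
By Lemma~\ref{l:local}, this integral varies on $[t,T)$ by at most
\[
C\lambda(t)^{-2/3}\int_t^T\|p\|\,dt'\la\lambda(t)^{1/3}.
\]
Letting $t\uparrow T$ gives $\nu(\{a_*\})=4\pi$.
\end{proof}

\appendix
\section{Holomorphic maps of small area}

\begin{lem}\label{l:hol}
Let $G$ be a holomorphic map from the unit disc to $\C P^1$, and let $A=\int(G^\#)^2$. There is an absolute constant $C$ such that the following hold on $\{|z|\le1/8\}$.
\begin{enumerate}
\item If $A\le\pi/2$, then $G^\#\le C$.
\item If $A\le3\pi/2$, then either $G^\#\le C$, or $|G^\#-Q_{\lambda',a'}|\le C$ for some $(\lambda',a')$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $n(b)$ be the number of preimages of $b$, counted with multiplicity. Its average over the sphere is $A/\pi$. So $\{n=0\}$ in case (1), and $\{n\le1\}$ in case (2), fill at least a quarter of the sphere.

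Choose $r\in[\frac12,1)$ such that the image of $\{|z|=r\}$ has length at most $C$. A thin neighborhood of this curve, of absolute width, fills less than a quarter of the sphere. Pick $b$ in the set above and outside this neighborhood, and rotate $b$ to $\infty$. Then $|G|\le C$ on $|z|=r$. Inside this circle, $G$ has no pole in case (1), and at most one simple pole in case (2).

If there is no pole, the maximum principle and Cauchy's estimate give $G^\#\le C$. Otherwise let $z_0$ be the pole. Then $(z-z_0)G$ is holomorphic and bounded by $C$ on $|z|\le r$. If $|z_0|\ge\frac14$, we again get $G^\#\le C$ on $|z|\le\frac18$.

If $|z_0|<\frac14$, write $G=c(z-z_0)^{-1}+h$ with $c\neq0$. Then $|h|+|h'|\le C$ on $|z|\le\frac14$. The M\"obius map $M=c(z-z_0)^{-1}+h(z_0)$ satisfies
\[
|G-M|\le C|z-z_0|,\qquad|G'-M'|\le C,\qquad|z-z_0|M^\#\le\frac{|M|+C}{1+|M|^2}\le C .
\]
Hence $|G^\#-M^\#|\le C+C|z-z_0|M^\#\le C$. Finally, $M^\#=Q_{\lambda',a'}$ for some $(\lambda',a')$.
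\end{proof}

\begin{thebibliography}{99}

\bibitem{BIKT} I.~Bejenaru, A.~Ionescu, C.~Kenig and D.~Tataru, Global Schr\"odinger maps in dimensions $d\ge2$: small data in the critical Sobolev spaces, \emph{Ann. of Math.} 173 (2011).

\bibitem{BT} I.~Bejenaru and D.~Tataru, Near soliton evolution for equivariant Schr\"odinger maps in two spatial dimensions, \emph{Mem. Amer. Math. Soc.} 228 (2014).

\bibitem{BW} J.~B.~van den Berg and J.~F.~Williams, (In-)stability of singular equivariant solutions to the Landau--Lifshitz--Gilbert equation, \emph{European J. Appl. Math.} 24 (2013).

\bibitem{CSU} N.-H.~Chang, J.~Shatah and K.~Uhlenbeck, Schr\"odinger maps, \emph{Comm. Pure Appl. Math.} 53 (2000).

\bibitem{DPW} J.~D\'avila, M.~del Pino and J.~Wei, Singularity formation for the two-dimensional harmonic map flow into $S^2$, \emph{Invent. Math.} 219 (2020).

\bibitem{DW} W.~Ding and Y.~Wang, Local Schr\"odinger flow into K\"ahler manifolds, \emph{Sci. China Ser. A} 44 (2001).

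\bibitem{DS} B.~Dodson and P.~Smith, A controlling norm for energy-critical Schr\"odinger maps, \emph{Trans. Amer. Math. Soc.} 367 (2015).

\bibitem{FHS} A.~Floer, H.~Hofer and D.~Salamon, Transversality in elliptic Morse theory for the symplectic action, \emph{Duke Math. J.} 80 (1995).

\bibitem{GKT} S.~Gustafson, K.~Kang and T.-P.~Tsai, Asymptotic stability of harmonic maps under the Schr\"odinger flow, \emph{Duke Math. J.} 145 (2008).

\bibitem{GNT} S.~Gustafson, K.~Nakanishi and T.-P.~Tsai, Asymptotic stability, concentration, and oscillation in harmonic map heat-flow, Landau--Lifshitz, and Schr\"odinger maps on $\R^2$, \emph{Comm. Math. Phys.} 300 (2010).

\bibitem{JXYZ} J.~Jendrej, J.~Xu, X.~Yuan and L.~Zhao, Quantized slow blowup dynamics for the energy-critical Schr\"odinger map flow, arXiv:2610.20313.

\bibitem{KK} K.~Kim and S.~Kwon, Construction of blow-up manifolds to the equivariant self-dual Chern--Simons--Schr\"odinger equation, \emph{Ann. PDE} 9 (2023).

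\bibitem{KKO} K.~Kim, S.~Kwon and S.-J.~Oh, Blow-up dynamics for smooth finite energy radial data solutions to the self-dual Chern--Simons--Schr\"odinger equation, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 57 (2024).

\bibitem{KMS} J.~Krieger, S.~Miao and W.~Schlag, A stability theory beyond the co-rotational setting for critical wave maps blow up, arXiv:2009.08843.

\bibitem{McG} H.~McGahagan, An approximation scheme for Schr\"odinger maps, \emph{Comm. Partial Differential Equations} 32 (2007).

\bibitem{MRR} F.~Merle, P.~Rapha\"el and I.~Rodnianski, Blowup dynamics for smooth data equivariant solutions to the critical Schr\"odinger map problem, \emph{Invent. Math.} 193 (2013).

\bibitem{MRR2} F.~Merle, P.~Rapha\"el and I.~Rodnianski, Type II blow up for the energy supercritical NLS, \emph{Camb. J. Math.} 3 (2015).

\bibitem{Per} G.~Perelman, Blow up dynamics for equivariant critical Schr\"odinger maps, \emph{Comm. Math. Phys.} 330 (2014).

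\bibitem{RR} P.~Rapha\"el and I.~Rodnianski, Stable blow up dynamics for the critical co-rotational wave maps and equivariant Yang--Mills problems, \emph{Publ. Math. IH\'ES} 115 (2012).

\bibitem{RS} I.~Rodnianski and J.~Sterbenz, On the formation of singularities in the critical $O(3)$ $\sigma$-model, \emph{Ann. of Math.} 172 (2010).

\bibitem{SW} C.~Song and A.~Waldron, Harmonic map flow for almost-holomorphic maps, arXiv:2009.07242.

\bibitem{Str} M.~Struwe, On the evolution of harmonic mappings of Riemannian surfaces, \emph{Comment. Math. Helv.} 60 (1985).

\bibitem{SSB} P.-L.~Sulem, C.~Sulem and C.~Bardos, On the continuous limit for a system of classical spins, \emph{Comm. Math. Phys.} 107 (1986).

\bibitem{WZZ} J.~Wei, Q.~Zhang and Y.~Zhou, Finite-time singularity formations for the Landau--Lifshitz--Gilbert equation in dimension two, arXiv:2210.05800.

\bibitem{Yin} Y.~Yin, Construction of infinite time bubble tower solutions for energy critical equivariant Schr\"odinger maps, arXiv:2610.05075.

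\end{thebibliography}

\end{document}
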